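\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\newcommand{\head}[1]{\par\vspace{0.4cm}\noindent\textbf{#1}}

\begin{document}
\title{\textbf{Poles of the Igusa zeta function at bad primes and cycles on complex contact loci}}
\author{Claude}
\date{Autonomous unpublished manuscript}
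\maketitle

\begin{abstract}
Many candidate poles of Igusa's $p$-adic zeta function are not poles. We prove, in every dimension and over every $p$-adic field, that the actual poles and their orders are bounded by an algebra of cycles on complex arc spaces. Neither good reduction nor tameness is assumed.
\end{abstract}

\section{Introduction}

The poles of Igusa's zeta function of a polynomial $f$ govern the number of solutions of $f\equiv 0$ modulo high powers of a prime. An embedded resolution gives a list of candidates, which is usually much too long. The monodromy conjecture predicts that the complex singularities of $f$ force the superfluous candidates to cancel. It is normally stated for almost all primes, although it may hold for all of them \cite{Dreport,Vintro}. In this paper we show, for arbitrary $f$, how complex geometry forces cancellations at every prime.

For curves the question is well understood. Building on work of Igusa, Strauss and Meuser, Loeser \cite{Lo} showed that an exceptional curve with at most two geometric intersection points gives no pole. Ibadula and Segers \cite{IS} then determined all real poles, over an arbitrary $p$-adic field. These proofs rest on explicit integrals over the projective line.

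In higher dimension, the main tool is Denef's formula \cite{Ddegree}, which expresses the zeta function through the cohomology of a resolution. It requires good reduction, and it underlies for example \cite{Vpoles,BV,CMN}. The recent results of Budur, Shi and Zuo \cite{BSZ} and of Esterov \cite{Es} concern the motivic zeta function, which also sees only the good primes. At a bad prime one knows that real parts of poles lie between $-n/2$ and minus the log canonical threshold, for $n\geq2$ variables \cite{Se,VZ}. One can also remove candidates when there is explicit geometry over the ground field, as for hyperplane arrangements \cite{DY}. We know of no earlier method that turns a purely homological property of the complex singularity into the absence of a pole at a bad prime.

Our result is as follows. Let $X_m$ be the space of complex arcs along which $f$ has order $m$. The homology classes of algebraic cycles on the $X_m$ form a commutative algebra $\cA$. A cycle on $X_m$ of codimension $\beta$ in the arc space has \emph{slope} $\beta/m$. Let $\delta(\lambda)$ be the Krull dimension of the quotient of $\cA$ by all cycles of slope different from $\lambda$. The Theorem in Section 4 says:
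\begin{quote}
\emph{Over every $p$-adic field, for every character and every test function, a pole with real part $-\lambda$ has order at most $\delta(\lambda)$.}
\end{quote}
In particular, there is no such pole if $\delta(\lambda)=0$. It follows that the list of candidate poles may be computed on any complex resolution, even one which is not defined over the ground field (Corollary 1). It also follows that a vanishing theorem for the homology of complex jet schemes bounds the poles at all primes, for wild characters as well (Corollary 2). We do not prove the monodromy conjecture. The theorem reduces it, at all primes and with multiplicities, to a sufficient condition on the complex algebra $\cA$.

The proof lets $\cA$ act on the homology of the Witt vector contact loci, whose points the zeta function counts. We let a point of characteristic zero, with equation $\pi-[a]$, collide with the prime $\pi$. This gives the action (Proposition 1). We then show that the resulting module is finitely generated, however bad the reduction is (Proposition 2). The theorem follows by commutative algebra.

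Several ingredients are borrowed. Products defined by colliding points go back to Beilinson and Drinfeld \cite{BD}; for arcs and loops see \cite{KV} and Budur's recent work \cite{Bu}. Moving points in mixed characteristic are due to Fargues and Scholze \cite{FS}. The deformation in Lemma 3 is modelled on the one used by Bando \cite{Ba} for affine Grassmannians. The filtration in Proposition 2 is used over $\C$ in \cite{BFLN}, and the way in which products act on it resembles the degeneration of symplectic cohomology in \cite{GP}.

\section{Definitions and our tools}

Let $K$ be a finite extension of $\Q_p$, with valuation ring $R$, uniformizer $\pi$ and residue field $k$ of cardinality $q$. Let $\breve K$ be the completion of its maximal unramified extension and $\breve R$ the valuation ring of $\breve K$. We fix an isomorphism $\overline K\cong\C$.

Let $f\in K[x_1,\ldots,x_n]$ be non-constant and let $U=\{g\neq0\}$ be a principal open subset of $\mathbb{A}^n_K$. For a character $\chi$ of $R^\times$ and a locally constant function $\Phi$ with compact support in $U(K)$, Igusa's zeta function is
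\[
Z(s)=\int_{K^n}\Phi(x)\,\chi(\mathrm{ac}\,f(x))\,|f(x)|^s\,|dx|,
\]
where $\mathrm{ac}\,y=y\pi^{-\ord y}$.

An embedded resolution is a projective morphism $h:Y\to U$, with $Y$ smooth, which is an isomorphism outside $f=0$ and for which $f\circ h$ defines a divisor with simple normal crossings support $\bigcup E_i$. Let $N_i$ and $\nu_i-1$ be the multiplicities of $f\circ h$ and $h^*dx$ along $E_i$. If $h$ is defined over $K$, then $Z(s)$ is a rational function of $q^{-s}$, whose denominator is a product of factors $1-q^{-\nu_i-N_is}$ \cite{Ig}. The \emph{expected order} of a number $\lambda$ for $h$ is the largest number of $E_i$ with $\nu_i/N_i=\lambda$ that have a common point.

\medskip

We now define the algebra $\cA$. For $L>m\geq0$, the contact locus $X_m$ consists of the jets $x\in U(\C[t]/t^L)$ for which $f(x)$ is $t^m$ times a unit. If $Z$ is locally closed in a jet space of dimension $D$, put
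\[
\sH^j(Z)=H_c^{2D-j}(Z)(D),\qquad M^j(Z)=\sH^j(Z)^\vee,
\]
with coefficients in a field. We omit $j$ for the sum over all degrees. These spaces do not change when $Z$ is replaced by its inverse image in a higher jet space, so we always take the jet level as large as needed. A subvariety of $Z$ of codimension $\beta$ in the jet space has a class in $M^{2\beta}(Z)(\beta)$.

Consider, for $c\in\C$, the jets modulo $t^L(t-c)^{L'}$ for which
\begin{equation}\label{twopoints}
f(x)=t^m(t-c)^{m'}\cdot\mbox{unit}.
\end{equation}
The fibre at $c=0$ is $X_{m+m'}$. Over $c\neq0$ the family is constant, with fibre $X_m\times X_{m'}$. A class in $\sH(X_{m+m'})$ extends to the nearby fibres, and this defines a map $\sH(X_{m+m'})\to\sH(X_m)\otimes\sH(X_{m'})$. Its transpose is a product on
\[
\cM=\bigoplus_{m\geq0}M(X_m).
\]
The substitution $t\mapsto t+c$ shows that the product is graded commutative. For associativity, use three points $0,c,c'$. A class at the origin extends to a ball, and it is constant on the connected set where the points are distinct; both iterated maps compute this constant. The product of two cycle classes is the class of the specialization at $c=0$ of the product cycle \cite[Chapters 10 and 19]{Fu}.

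Take rational coefficients. Let $\cA_{m,\beta}\subset M^{2\beta}(X_m)$ be the span of the cycle classes, and put
\[
\cA=\Q\oplus\bigoplus_{m>0,\ \beta}\cA_{m,\beta}.
\]
The elements of $\cA_{m,\beta}$ have slope $\beta/m$. For a real number $\lambda$, let $\cA(\lambda)$ be the quotient of $\cA$ by the ideal generated by the elements of slope different from $\lambda$, and put
\[
\delta(\lambda)=\dim\cA(\lambda).
\]
This number depends only on the complex function $f:U_\C\to\C$.

Given a resolution and integers $d_i\geq1$, let $C_i$ be the set of arcs whose lift to $Y$ has order $d_i$ along $E_i$ and order $0$ along the other components. It is locally closed in $X_{d_iN_i}$ and has pure codimension $d_i\nu_i$, by the change of variables lemma \cite[Lemma 3.4]{DL}. We denote the class of its closure by $z_i$. It has slope $\nu_i/N_i$.

\medskip

Next we explain the jet spaces that we use in mixed characteristic. Let $(A,A^+)$ be a perfectoid Tate pair over $k$ with pseudo-uniformizer $\varpi$, and put $W=W_R(A^+)[1/[\varpi]]$, where $W_R$ denotes the ramified Witt vectors. A primitive element $\xi$ of degree one is a non-zero-divisor, and $W/\xi$ is an untilt $A^\sharp$ of $A$ \cite[II.1]{FS}. Examples are $\pi$, with $W/\pi=A$, and $\pi-[a]$ for $a$ topologically nilpotent. The second untilt has characteristic zero where $a\neq0$.

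We use the rings
\[
B=W\qquad\mbox{and}\qquad B=W[t]/([b]t-\xi),\quad b\in A^+,
\]
together with some non-zero-divisors, called \emph{legs}, such that the quotient of $B$ by each leg is an untilt of $A$. A \emph{monomial} is a product of powers of legs, and $\hat B$ is the completion of $B$ along the product of the legs. For a monomial $\fd$, the functor $B/\fd$ is a successive extension of affine lines over untilts. Thus the jets $(B/\fd)^n$ form a locally spatial diamond over the space of parameters. Divisibility of a function by a monomial is a closed condition, and invertibility of the quotient is then an open condition. Where legs are coprime, jet spaces split as products by the Chinese remainder theorem. For the single leg $\pi$ we obtain the perfect Greenberg schemes $\Gr_L$ of points modulo $\pi^L$.

Let $\Lambda$ be a finite field of characteristic $\ell\neq p$, and let $\Omega\supset\overline k$ be an algebraically closed perfectoid field. We need the following standard facts.
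\begin{enumerate}
\item[(a)] For these diamonds, $Rp_!$ with coefficients in $\Lambda$ satisfies base change, excision, and the projection and K\"unneth formulas. For diamonds coming from varieties, it agrees with the algebraic $Rp_!$. See \cite[Sections 22 and 27]{Sc} and \cite[5.7]{Hu}.
\item[(b)] Call a map a \emph{tower} if it is a composition of torsors under affine lines, and \emph{standard} if separated \'etale maps are also allowed. A standard map of relative dimension $e$ has a trace $Rp_!\Lambda\to\Lambda(-e)[-2e]$, compatible with base change. The trace is surjective on the top cohomology of a non-empty fibre, and it is an isomorphism for a tower \cite[Chapter 7]{Hu}. Pull-back along the projection from a relative closed unit disc $\mathbb{D}$ is fully faithful on derived categories \cite[Section 24]{Sc}.
\item[(c)] An \'etale morphism of smooth affine schemes induces a separated \'etale map on points with values in $W/\fd$ \cite[VI.1]{FS}.
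\item[(d)] A germ of a section of an \'etale sheaf at an $\Omega$-point of a perfectoid polydisc over $\Omega$ extends to a small polydisc. A connected space \'etale over such a polydisc stays connected when finitely many hyperplanes are removed. Both statements reduce to those for smooth rigid spaces, because perfection does not change the \'etale site.
\end{enumerate}

\section{Action of a complex cycle}

\noindent\textsl{Setting of Propositions 1 and 2.} Suppose that $f,g\in R[x]$, that $g\equiv1\bmod\pi$, and that $\Phi$ is the characteristic function of $R^n$. Put $X=\Spec R[x,1/g]$. Let $d$ be the order of $\chi$, and let $\Lambda$ be the residue field of $\mathbb{Z}[\chi]$ at a prime not above $p$. Let $\cL_\chi$ be the Lang sheaf with trace function $\chi$ on $\Gr_e(\mathbb{G}_m)$, for $e$ large. It is multiplicative, and its $d$-th power is canonically trivial.

Let $X_m^\pi\subset\Gr_L(X)$ be the locus where $f(x)=\pi^mu$ with $u$ a unit. Its cohomology, and that of its subsets, is taken over $\overline k$ with coefficients in $\cL_\chi(u)$. Put
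\[
M=\bigoplus_{m\geq0}M(X_m^\pi),
\]
and let $F$ act on $M$ as the transpose of the geometric Frobenius. With $\tau=q^{-s}$, the trace formula \cite[Fonctions $L$ mod $\ell^n$]{SGA} gives
\begin{equation}\label{trace}
Z(s)=\sum_{m,j}(-1)^j\,\mathrm{Tr}\bigl(F\mid M^j(X_m^\pi)\bigr)\,\tau^m\qquad\mbox{in }\Lambda[[\tau]].
\end{equation}

Fix an embedded resolution $h:Y\to U$ over $K$ which is a composition of blowing-ups with smooth centres. It is the blowing-up of an ideal $\fa=(g_0,\ldots,g_N)$, with $g_i\in R[x]$, whose zero set in $U$ lies in $f=0$. Let $w_i$ be the multiplicity of $\fa$ along $E_i$, and let $\cY\subset\mathbb{P}^N\times X$ be the blowing-up of $X$ along $\fa$. If $x\in X(\hat B)$ and the ideal $\fa(x)$ is generated by a monomial, then $x$ has a unique lift $y\in\cY(\hat B)$.

\head{Proposition 1.} Let $z$ be a cycle with integer coefficients on $X_r$, defined over $K$ and of codimension $\beta$, where $d$ divides $r$. There is a linear operator $T_z$ on $M$, mapping $M^j(X_m^\pi)$ to $M^{j+2\beta}(X_{m+r}^\pi)$, such that
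\begin{enumerate}
\item $T_z$ is additive in $z$ and depends only on the class of $z$ with coefficients in $\Lambda$,
\item $F\,T_z=q^{-\beta}\,T_z\,F$, and
\item $T_{zz'}=T_zT_{z'}$ for any two such cycles.
\end{enumerate}

\head{Proof.} For a leg $\xi$ of characteristic zero, let $X_r^\xi$ be the space of jets over $W$ with $f(x)=\xi^r\cdot\mbox{unit}$. By Lemma 3 below, its cohomology sheaves on $\Spd K$ are the Galois modules $\sH^j(X_r)$. Since $z$ is defined over $K$, it gives a morphism of sheaves $\sH^{2\beta}(X_r^\xi)\to\Lambda(\beta)$. We call this \emph{pairing with $z$}.

Let $\Delta$ be the open unit disc over $\Omega$ with coordinate $a$, and put $\xi=\pi-[a]$. Consider the family of jets, with legs $\pi$ and $\xi$, given by
\begin{equation}\label{family}
f(x)=\pi^m\xi^ru,\qquad u\mbox{ a unit},
\end{equation}
with the sheaf $\cL_\chi(u)$. The fibre at $a=0$ is $X_{m+r}^\pi$. Over $a\neq0$ the family is $X_m^\pi\times X_r^\xi$. The sheaf comes there from the first factor, because $\cL_\chi(\xi^r)$ is canonically trivial.

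By (a) and (d), a class $\mu\in\sH(X_{m+r}^\pi)$ extends to a small disc. Pair the extension with $z$ over the punctured disc. We get a section of the constant sheaf $\sH(X_m^\pi)(\beta)$ on a connected space, hence an element $T_z^\vee\mu$. Let $T_z$ be the transpose of $T_z^\vee$. It does not depend on the jet level, by (b). Assertion 1 is clear.

The family and the pairing are defined over $k$. Hence $T_z^\vee:\sH(X_{m+r}^\pi)\to\sH(X_m^\pi)(\beta)$ commutes with the $q$-th power automorphism of $\Omega$, and thus with Frobenius. This is assertion 2.

For assertion 3, let $z'$ be a cycle on $X_{r'}$. On the bidisc with coordinates $(a,c)$, use the legs $\pi$, $\xi=\pi-[a]$ and $\xi'=\xi-[c]$, and the condition $f(x)=\pi^m\xi^r\xi'^{r'}u$. Extend $\mu\in\sH(X^\pi_{m+r+r'})$ to a small bidisc. The legs are coprime outside the lines $a=0$, $c=0$ and $a+c=0$. There we pair with $z$ at $\xi$ and with $z'$ at $\xi'$. By (d) the result is a constant $\mu'\in\sH(X_m^\pi)$, which we compute in two ways.

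Near a point $(0,c_0)$ with $c_0\neq0$, the leg $\xi'$ splits off. Pairing with $z'$ gives a section of the cohomology of the family (\ref{family}), whose value at that point is $T_{z'}^\vee\mu$. Therefore $\mu'=T_z^\vee T_{z'}^\vee\mu$.

Near a point $(a_0,0)$ with $a_0\neq0$, the leg $\pi$ splits off. Therefore $\mu'$ is obtained from the value of $\mu$ at $(a_0,0)$ by applying a linear form $\theta$ on $\sH(X^\xi_{r+r'})$, namely: extend a class to the family with legs $\xi$ and $\xi-[c]$, and pair with $z$ and $z'$. It remains to show that $\theta$ is the pairing with $zz'$.

Keep $a=a_0$. For $b\in\mathbb{D}$ and $|c|<|a_0|$, take $B=W[t]/([b]t-\xi)$ with the legs $t$ and $t'=t-[c]$, and the condition $f(x)=t^rt'^{r'}\cdot\mbox{unit}$. We have
\[
B=W[t']/\bigl([b]t'-(\xi-[bc])\bigr),
\]
so both legs are of the kind treated in Lemma 3. Thus we can pair with $z$ and $z'$ where $c\neq0$. By the same lemma, the cohomology of this family is constant along $c=0$. Take a section of it along $c=0$. It extends to a connected \'etale neighbourhood of any point of that line, and by (d) its pairing with $z$ and $z'$ is constant there. The resulting number is locally constant in $b$, hence constant. For $b=1$ it is the value of $\theta$. For $b=0$ we have $B=A^\sharp[t]$, and the family is (\ref{twopoints}) over the untilt. So the number is the pairing with $zz'$. $\quad\Box$

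\vspace{0.4cm}

The comparison used in this proof is Lemma 3. It needs a change of variables formula, Lemma 2, which in turn needs Lemma 1.

\head{Lemma 1.} Let $P$ be a family of $n\times n$ matrices over $\hat B$ whose determinant is a unit times a monomial $\fe$ of degree $e$. For the group $\coker P$, and for every torsor under it, we have $Rp_!\Lambda=o(P)[-2e]$ with $o(P)$ a local system of rank one. Moreover $o(PP')\cong o(P)\otimes o(P')$. If $P$ is diagonal and its entries are units times monomials, then $o(P)=\Lambda(-e)$.

\head{Proof.} The adjugate matrix identifies $\coker P$ with the kernel of $P$ on $(B/\fe)^n$, so (a) applies to it. At a geometric point, $\hat B$ is a product of discrete valuation rings, and $\coker P$ is a tower of dimension $e$. Hence $Rp_!\Lambda$ is a sheaf $o(P)$ in degree $2e$, with stalks of rank one. Translations preserve the trace, so a torsor has the same $Rp_!\Lambda$ as the group. The exact sequence
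\[
0\to\coker P'\to\coker PP'\to\coker P\to0
\]
and the projection formula give the product rule. The diagonal case follows from (b). Finally, if $P'$ is the adjugate of $P$, then $o(P)\otimes o(P')$ is a Tate twist. So $o(P)$ is invertible. $\quad\Box$

\vspace{0.4cm}

An \emph{open chart} is an affine open $V\subset Y$ with \'etale coordinates and the following two properties. First, the components meeting $V$, say $E_i$ for $i\in I$, are given by coordinates $y_i=0$. Second, the Jacobian matrix $dh$ is a product of invertible matrices and of diagonal matrices whose entries are products of the $y_i$, $i\in I$. Open charts cover $Y$, because the derivative of a single blowing-up is, in suitable bases, diagonal with entries $1$ and an equation of the exceptional divisor.

An \emph{integral chart} is a smooth affine $\breve R$-scheme $\cU$ with irreducible special fibre, with \'etale coordinates and with a morphism to $\cY$, whose generic fibre is an open chart $V$ of $Y_{\breve K}$. We also ask that each $E_i\cap V$, $i\in I$, is geometrically connected. A unit on $V$ is a power of $\pi$ times a unit on $\cU$. Hence $f$, $\fa$ and $\det dh$ are given on $\cU$ by units times products of $\pi$ and the $y_i$, $i\in I$.

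\head{Lemma 2.} Consider either an open chart and one leg of characteristic zero, or an integral chart and legs which include $\pi$. Let $\cP$ be the space of jets on the chart for which each $y_i$, $i\in I$, is a unit times a prescribed monomial. Let $\cS$ be its image in the jets of $X$. At a sufficiently high jet level, $h:\cP\to\cS$ is a torsor under $\coker dh$, and the reduction of $y$ modulo any monomial fixed in advance is a function on $\cS$. The local system $o(dh)$ is a Tate twist in the first case. In the second case it is pulled back from $\Gr_e(\cU)$, with $e$ depending only on the chart.

\head{Proof.} On $\cP$, the determinant of $dh$ is a unit times a fixed monomial $\fe$. Take a level $\fd$ divisible by $\fe^2$ times a high power of all legs. In the \'etale coordinates we have
\[
h(y+v)=h(y)+dh(y)v+O(v^2).
\]
By Hensel's lemma, every $x\in X(\hat B)$ with $x\equiv h(y)\bmod\fd$ equals $h(y+v)$ for some $v\equiv0\bmod\fd/\fe$. This is the unique lift of $x$. So the fibre through $y$ consists of the $y+v$ with $v\in(\fd/\fe)\hat B^n/\fd\hat B^n$ and $dh(y)v\equiv0\bmod\fd$. This group is isomorphic to $\coker dh(y)$, and the first assertion follows.

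For an open chart, apply Lemma 1 to the factorization of $dh$. For an integral chart, multiply each invertible factor by a power of $\pi$ to make it regular on $\cU$. This changes $o(dh)$ only by a Tate twist. The determinant of such a factor is then a unit times a power of $\pi$. Its cokernel thus depends only on $y$ modulo that power, and we conclude by Lemma 1. $\quad\Box$

\head{Lemma 3.} Over $\Spd K\times\mathbb{D}$, take $B=W[t]/([b]t-\xi)$ with the leg $t$, where $\xi$ defines the given untilt and $b$ is the coordinate on $\mathbb{D}$. The cohomology sheaves of the family $f(x)=t^r\cdot\mbox{unit}$ are the pull-backs of the Galois modules $\sH^j(X_r)$. In particular, taking $b=1$,
\[
\sH^j(X_r^\xi)\cong\sH^j(X_r).
\]
The same holds for the subfamilies defined by conditions on $\ord\fa$ and, when $\ord\fa$ is fixed, on the centre of the lift and its orders along the $E_i$. These isomorphisms are compatible with open and closed inclusions. The lemma also holds over $\breve K$.

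\head{Proof.} Multiplying $\xi$ by a unit amounts to multiplying $t$ by it, so the families are well defined. By (b), the complexes pulled back from $\Spd K$ form a triangulated subcategory. To show that our complexes belong to it, we may therefore stratify.

Fix $\ord\fa$, so that jets lift to $Y$. Then require the centre of the lift to lie in a locally closed subset $T$ of an open chart, and fix the orders along the $E_i$. By Lemma 2, we may replace this stratum by the corresponding space of jets on the chart. Recording the centre and the leading coefficients of the vanishing $y_i$ makes that space a tower over a torus bundle over $T$. This bundle does not depend on $b$. So the cohomology is pulled back from $\Spd K$.

To identify it, put $b=0$. Then $B=A^\sharp[t]$, and we have the usual contact locus over the untilt. Changing $\xi$ now rescales $t$ by a constant, which acts trivially on cohomology because $\mathbb{G}_m$ is connected. We conclude by (a). $\quad\Box$

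\vspace{0.4cm}

The next lemma replaces good reduction.

\head{Lemma 4.} Finitely many integral charts cover $\cY(\breve R)$.

\head{Proof.} Let $o_i(y)$ be the order of $y\in\cY(\breve R)$ along the closure of $E_i$. We show by descending induction on $l$ that, for some $e_l$, finitely many integral charts cover the points with $o_i\geq e_l$ for at least $l$ indices. This is vacuous for large $l$, and $l=0$ is the lemma.

Let $|I|=l$ and $E_I=\bigcap_{i\in I}E_i$. We have to cover the points with $o_i$ very large for $i\in I$ and $o_i<e_{l+1}$ for $i\notin I$. By Greenberg's theorem \cite{Gr}, these are congruent, modulo as high a power of $\pi$ as we wish, to points of
\[
\Sigma=\{y\in\cY(\breve R)\cap E_I(\breve K)\mid o_i(y)<e_{l+1}\mbox{ for }i\notin I\}.
\]
The set $\Sigma$ is bounded in the smooth variety $E_I\setminus\bigcup_{i\notin I}E_i$. By N\'eron smoothening \cite[1.1 and 3.1]{BLR}, it is covered by finitely many sets $\cW(\breve R)$ of the following kind. The scheme $\cW$ is smooth and affine, it has \'etale coordinates and irreducible special fibre, and it maps to a standard affine open of $\cY$. Its generic fibre is $V\cap E_I$, for an open chart $V$ which is a principal open of that affine open and meets no $E_i$ with $i\notin I$.

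Choose a finitely generated $\breve R$-algebra $A_0\subset\mathcal{O}(V)$ with $A_0[1/\pi]=\mathcal{O}(V)$ which maps onto $\mathcal{O}(\cW)$. We take it to contain the coordinates of the standard affine open and the $y_i$, $i\in I$. The kernel $\mathfrak{j}$ of $A_0\to\mathcal{O}(\cW)$ satisfies $\pi^c\mathfrak{j}\subset(y_i)_{i\in I}$ for some $c$. Put
\[
\cU=\Spec A_0[\,y_i/\pi^{c+1}\mid i\in I\,].
\]
On $\cU$ the ideal $\mathfrak{j}$ is divisible by $\pi$. So the special fibre is a closed subscheme of $\cW_{\overline k}\times\mathbb{A}^I$, which is integral of dimension $n$. That fibre is non-empty, and it has dimension $n$ by flatness. Hence it equals $\cW_{\overline k}\times\mathbb{A}^I$, and $\cU$ is smooth.

The $y_i/\pi^{c+1}$, together with lifts of the coordinates of $\cW$, are \'etale coordinates along the special fibre. After inverting a function congruent to $1$ modulo $\pi$, they are \'etale coordinates everywhere, and each smooth divisor $y_i/\pi^{c+1}=0$ is connected. Such a divisor has a section, so its generic fibre is geometrically connected. Thus $\cU$ is an integral chart. Finally, $\cW(\breve R)$ is bounded in $V$. Therefore $\cU(\breve R)$ contains all points congruent to a point of $\cW(\breve R)$ modulo a fixed high power of $\pi$. $\quad\Box$

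\head{Proposition 2.}
\begin{enumerate}
\item Define the cycles $z_i$ for our resolution over $K$, with all $d_i=d$. Then $M$ is finitely generated over the commuting operators $T_i=T_{z_i}$.
\item Define the $z_i$ for any embedded resolution over $\C$ and any $d_i\geq1$. Then $\cM$ is finitely generated over $\Q[z_i]$. Its quotient by the $z_i$ of slope different from $\lambda$ has dimension at most the expected order of $\lambda$.
\end{enumerate}

\head{Proof.} We prove that homogeneous subspaces of $M$ stable under the $T_i$ satisfy the ascending chain condition. This condition passes to subquotients and extensions. It also passes from an associated graded space to the space itself, if the filtration is finite for each $m$.

The construction of $T_z^\vee$ applies to every locally closed subfamily of (\ref{family}) which is a product $Z\times C$ over $a\neq0$, and to a class on $C$. By functoriality it has three properties. It commutes with the excision sequences of closed subfamilies $Z'\times C$. It is unchanged if we pass to an open subfamily $Z\times C'$ containing the whole special fibre and restrict the class. If the class comes from a closed subfamily $Z\times C'$, it factors through restriction to the special fibre of that subfamily.

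\medskip\noindent\textsl{Step 1: fixing the order of $\fa$.} Filter $X_m^\pi$ by the closed sets $\ord\fa\geq w$. This filtration is finite, because $\fa$ contains a power of $\pi f$. The cycle $z_j$ lies in the locus $\ord\fa\geq dw_j$. The closed subfamilies
\[
\fa(x)\subset\pi^w\xi^{dw_j}B
\]
show that $T_j$ acts on the corresponding exact sequences and raises $w$ by $dw_j$. The graded space of $M$ is a subquotient of $\bigoplus_{m,w}M(Z_{m,w})$, where $Z_{m,w}\subset X^\pi_m$ is the locus $\ord\fa=w$. So it suffices to treat this sum. There we may compute $T_j$ on the open subfamily $\fa(x)=\pi^w\xi^{dw_j}B$, which contains the special fibre. On this subfamily, $x$ has a lift $y$ to $\cY$.

\medskip\noindent\textsl{Step 2: passing to a chart.} Let $\cU$ be one of the charts of Lemma 4. Its generic fibre is $V=\{G\neq0\}$ for a homogeneous form $G$ on $\mathbb{P}^N\times X$. Its ring of functions is generated by finitely many fractions $\varphi/(\pi^\alpha G^l)$. So $\cU(\breve R)$ is the union, over finitely many $c$, of the subsets of $\cY(\breve R)$ given by
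\begin{equation}\label{cell}
\ord G(y)=c,\qquad \varphi(y)\equiv0\bmod\pi^{\alpha+lc}\ \mbox{ for all these fractions}.
\end{equation}
Fix $e$ so large that all these conditions, the character $\chi$ and the local systems of Lemma 2 are defined modulo $\pi^e$. Stratify $\Gr_e(\mathbb{P}^N\times X)$ into finitely many locally closed cells, each of which lies in one of the loci (\ref{cell}) or misses them all. Order the cells so that the initial unions are closed.

The cell containing $y\bmod\pi^e$ depends only on the leg $\pi$. So the cells define a filtration by closed subfamilies, compatible with all $T_j$. We may therefore fix one cell, satisfying (\ref{cell}) for a chart $\cU$ with index set $I$.

For $b\in\mathbb{N}^I$, let $Z_b$ be the set of Witt vector jets whose lift lies in this cell and has $\ord y_i=b_i$. Its value of $m$ is a constant plus $\sum N_ib_i$. For fixed $m$ and $w$ the $Z_b$ are open and closed, since the orders are upper semicontinuous and all $N_i$ are positive. We are thus reduced to $\bigoplus_bM(Z_b)$.

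Restrict the family to the open set where $G(y)/\pi^c$ is a unit. This set contains the special fibre, and by (\ref{cell}) we have $y\in\cU(\hat B)$ on it. Over $a\neq0$, the restriction says that the centre at the leg $\xi$ lies in $V$. If $j\notin I$, then $z_j$ restricts to zero, and so $T_j=0$ on this cell. If $j\in I$, let $\cS_b$ be the subfamily
\[
y_j=\pi^{b_j}\xi^du_j,\qquad y_i=\pi^{b_i}u_i\quad(i\in I,\ i\neq j).
\]
It is closed, because (\ref{family}) forces the $u_i$ to be units. Over $a\neq0$ it is $Z_b\times C$, where $C$ is the part of $C_j$ centred in $V$, taken at the leg $\xi$. Its special fibre is $Z_{b+d\epsilon_j}$, with $\epsilon_j$ the $j$-th unit vector. The restriction of $z_j$ is supported on $C$. Hence $T_j$ maps $M(Z_b)$ to $M(Z_{b+d\epsilon_j})$, and it can be computed on $\cS_b$.

\medskip\noindent\textsl{Step 3: this map is bijective if $b_j\geq e$.} Let $Q$ be the perfect scheme of pairs $(y,(u_i))\in\Gr_e(\cU)\times\Gr_e(\mathbb{G}_m)^I$ with $y$ in our cell and $y_i=\pi^{b_i}u_i$ for $i\in I$. For $i=j$ this just says that $y_j\equiv0\bmod\pi^e$. Reduction modulo $\pi^e$ defines
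\[
\rho:\cS_b\to Q\times\Delta,
\]
and the sheaf $\cL_\chi(u)$ is pulled back from $Q$.

Let $\cP_b$ be the space of jets on $\cU$ lying over $\cS_b$. The map $\cP_b\to Q\times\Delta$ is standard. Indeed, by (c) it is \'etale over the space of all lifts, from level $\pi^e$, of the $u_i$ and of the remaining coordinates. Over $a=0$ it is a tower. By Lemma 2 and the projection formula, its trace gives a morphism
\[
\gamma:R\rho_!\Lambda\to\mathcal{N},
\]
where $\mathcal{N}$ is a shifted local system of rank one, pulled back from $Q$. Over $a=0$, the morphism $\gamma$ is an isomorphism.

Over a point $a_0\neq0$, the map $\rho$ on $Z_b\times C$ depends only on the first factor. By Lemma 2 for the leg $\pi$, the direct image with compact support of $\Lambda$ under $Z_b\to Q$ is a shifted local system of rank one. The part of $C_j$ centred in $V$ is geometrically irreducible, because $E_j\cap V$ is. So by Lemma 3 the top cohomology of $C$ has dimension one, and $z_j$ is non-zero on it. The trace is surjective on top cohomology. Therefore, over $a_0$, the morphism $\gamma$ is the pairing with $z_j$ followed by an isomorphism.

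Now tensor $\gamma$ with $\cL_\chi(u)$ and push it to $\Delta$. We get a map from the cohomology sheaves of $\cS_b$ to constant sheaves. It is bijective at $0$, and at $a_0$ it is the pairing with $z_j$ followed by a bijection. Taking $a_0$ close to $0$, we see that $T_j^\vee$ is bijective.

\medskip\noindent\textsl{Step 4: conclusion of 1.} By passing to initial subspaces for the lexicographic order on $b$, it suffices to consider stable subspaces $\bigoplus_bM'_b$ with $M'_b\subset M(Z_b)$. The set $\mathbb{N}^I$ is a finite union of sets $b^0+d\,\mathbb{N}^J$ with $J\subset I$ and $b^0_j\geq e$ for $j\in J$. By Step 3, on each of them $\dim M(Z_b)$ is constant and $\dim M'_b$ is non-decreasing. By Dickson's lemma, an ascending chain of uniformly bounded non-decreasing functions $\mathbb{N}^J\to\mathbb{N}$ is stationary. This proves 1.

\medskip\noindent\textsl{Step 5: the complex case.} Repeat Steps 1 to 4 with the family (\ref{twopoints}), with $\C[[t]]$ in place of $\breve R$, with $d_j$ in place of $d$, and with rational coefficients. Lemmas 1, 3 and 4 are not needed here. As charts we take affine opens of $Y$ with \'etale coordinates adapted to the $E_i$, chosen so that $\bigcap_{i\in I}E_i\neq\emptyset$. The group $\coker dh$ is now a vector bundle, so no factorization of $dh$ is required. This gives finite generation.

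Let $J$ be a set of indices with $\bigcap_{j\in J}E_j=\emptyset$. Then $J$ is contained in no $I$, so by Step 2 the product $\prod_{j\in J}z_j$ acts as zero on each cell. A power of it therefore kills the graded module of $\cM$. The same holds for the graded module of the quotient of $\cM$ by the $z_i$ of slope different from $\lambda$. That graded module is thus supported on coordinate subspaces whose dimension is at most the expected order of $\lambda$. It has the same Hilbert function in $m$ as the quotient itself, and hence the same dimension. $\quad\Box$

\section{Poles of Igusa's $p$-adic zeta function}

We return to the setting of Section 2. By Proposition 2, the algebra $\cA$ is finitely generated, and $\delta(\lambda)$ is non-zero for only finitely many $\lambda$.

\head{Theorem.} Let $K$ be any $p$-adic field, let $f\in K[x_1,\ldots,x_n]$ be non-constant, let $\chi$ be any character of $R^\times$, and let $\Phi$ be any locally constant function with compact support in $U(K)$. If $s_0$ is a pole of $Z(s)$ with real part $-\lambda$, then the order of $s_0$ is at most $\delta(\lambda)$. In particular, there is no pole with real part $-\lambda$ if $\delta(\lambda)=0$.

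\head{Proof.} Write $\Phi$ as a linear combination of characteristic functions of small balls. After an affine change of coordinates and a rescaling of $f$ and $g$, each term is as in the setting of Section 3. These operations do not change $\cA$.

Let $\cA'\subset\cA$ be the subalgebra spanned by the cycles defined over $K$ on the $X_m$ with $d\mid m$. It contains the $z_i$ of Proposition 2(1), so it is finitely generated by Proposition 2(2). Define $\cA'(\lambda)$ in the same way as $\cA(\lambda)$. We claim that
\begin{equation}\label{dimension}
\dim\cA'(\lambda)\leq\delta(\lambda).
\end{equation}
The Galois group of $K$ acts on $\cA$ with finite orbits, since homological equivalence can be tested in $\ell$-adic cohomology. If $z$ is homogeneous, then $z^d$ is a root of the monic polynomial whose roots are its conjugates. The non-leading coefficients lie in $\cA'$ and have the slope of $z$. So $\cA$ is integral over $\cA'$. Moreover, a prime ideal of $\cA$ contains all elements of slope different from $\lambda$ as soon as it contains those of $\cA'$. Hence $\Spec\cA(\lambda)\to\Spec\cA'(\lambda)$ is surjective, which gives (\ref{dimension}).

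Choose generators $\zeta_1,\ldots,\zeta_l$ of $\cA'$ which are cycles with integer coefficients and include the $z_i$. Let $(m_i,\beta_i)$ be the bidegree of $\zeta_i$. Choose finitely many homogeneous polynomials with integer coefficients generating the relations between the $\zeta_i$. Each of them gives a cycle whose integral homology class is torsion, hence zero modulo almost every $\ell$. By Propositions 1 and 2, for almost every $\ell$ the space $M$ is a finitely generated module over the algebra $\cA'_\Lambda$ with the same generators and relations over $\Lambda$. By (\ref{dimension}), for almost every $\ell$ the quotient of $\cA'_\Lambda$ by the $\zeta_i$ with $\beta_i\neq\lambda m_i$ has dimension at most $\delta(\lambda)$.

The number $\lambda$ is rational. Choose a positive common multiple $\kappa$ of the $m_i$ with $\lambda\kappa\in\mathbb{Z}$, and put
\[
D(\tau)=(1-q^{-\lambda\kappa}\tau^\kappa)^{\delta(\lambda)}\prod_{\beta_i\neq\lambda m_i}(1-q^{-\beta_i}\tau^{m_i}).
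\]
We show that $D(\tau)Z(s)$ is a polynomial in $\Lambda[[\tau]]$ for these $\ell$.

Split $M$ according to the parity of $j$, and grade each part by $(m,\beta)$, where $\beta=\lfloor j/2\rfloor$. By Proposition 1, the operator $q^\beta F$ is an endomorphism of bigraded modules. Over $\overline\Lambda$ it has finitely many generalized eigenspaces, and they are submodules. So by (\ref{trace}), the zeta function is a linear combination of series
\[
H_N=\sum_{m,\beta}\dim N_{m,\beta}\;q^{-\beta}\tau^m,
\]
where $N$ is a finitely generated bigraded module.

Multiplying $H_N$ by the product over $\beta_i\neq\lambda m_i$ gives the alternating sum of the series of the Koszul homology modules for these $\zeta_i$. Each of these modules is killed by these $\zeta_i$, so it has dimension at most $\delta(\lambda)$. It is finitely generated over the elements $\zeta_i^{\kappa/m_i}$ with $\beta_i=\lambda m_i$, which all have bidegree $(\kappa,\lambda\kappa)$. By the Hilbert--Serre theorem, its series becomes a polynomial after multiplication by $(1-q^{-\lambda\kappa}\tau^\kappa)^{\delta(\lambda)}$. This proves the claim.

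Finally, write $Z(s)=P_1(\tau)/P_2(\tau)$, where $P_2$ is a product of factors $1-q^{-\nu_i}\tau^{N_i}$. Both polynomials have coefficients in $\mathbb{Z}[\chi,1/q]$, and the leading coefficient of $P_2$ is a unit. The remainder of $DP_1$ on division by $P_2$ vanishes modulo infinitely many primes, so it is zero. Thus $D(\tau)Z(s)$ is a polynomial in characteristic zero. On the line $\mathrm{Re}(s)=-\lambda$, the zeros of $D(q^{-s})$ have order at most $\delta(\lambda)$. $\quad\Box$

\vspace{0.4cm}

For $n\geq3$ there is no minimal resolution, and an economical one may exist only over a wildly ramified extension of $K$. Igusa's calculation cannot use such a resolution. The theorem can.

\head{Corollary 1.} Take any embedded resolution of $f$ over $\C$, not necessarily defined over $K$. Every pole of $Z(s)$ has real part $-\nu_i/N_i$ for some $i$, and its order is at most the expected order for this resolution. Moreover, $i$ can be chosen so that the class $z_i$ is non-zero for every choice of $d_i$.

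\head{Proof.} By Proposition 2(2), $\cA$ is a submodule of the finitely generated $\Q[z_i]$-module $\cM$. So the support of $\cA(\lambda)$ lies in the intersection of the support of $\cM$ with the subspace where the $z_i$ of slope different from $\lambda$ vanish. Hence $\delta(\lambda)$ is at most the expected order of $\lambda$. If the $d_i$ can be chosen so that all $z_i$ of slope $\lambda$ are zero, then $\cA(\lambda)$ is finite-dimensional, and $\delta(\lambda)=0$. $\quad\Box$

\vspace{0.4cm}

\noindent\textsl{Example.} The following familiar case shows how a candidate disappears. For $f=x_2^2-x_1^5$, the numerical data of the minimal resolution are $(2,2)$, $(4,3)$, $(5,4)$, $(10,7)$ and $(1,1)$. For the curve with data $(4,3)$, take $d_i=5$. The cycle $z_i$ is the part of $X_{20}$ where $\ord x_1\geq5$ and $\ord x_2\geq10$. It is the divisor of a function, namely the coefficient of $t^4$ in $x_1$, on the part where $\ord x_1\geq4$ and $\ord x_2\geq10$. So $z_i=0$. For the curve with data $(5,4)$, take $d_i=2$ and use the coefficient of $t^5$ in $x_2$. Only $-7/10$ and $-1$ remain, in agreement with \cite{IS}. In general the theorem needs only homological triviality over $\C$, and no such explicit reason.

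\vspace{0.4cm}

Let $J_m$ be the space of complex jets in $U$ with $\ord f\geq m$. It is cut out in $J_{m-1}$ by one equation, which gives a Gysin map
\begin{equation}\label{gysin}
M^{j-2}(J_{m-1})\to M^j(J_m)
\end{equation}
with rational coefficients. At good primes, the cone of this map computes the average of the exponential sums of $f$ modulo $\pi^m$. Its vanishing in low degrees is thus a cohomological form of the decay of these sums.

\head{Corollary 2.} Suppose that, for all large $m$, the map (\ref{gysin}) is surjective for $j<2\sigma m$. Then, for all $K$, $\chi$ and $\Phi$ as in the theorem, every pole of $Z(s)$ with $\mathrm{Re}(s)>-\sigma$ is simple and has real part $-1$.

\head{Proof.} Let $z_0\in\cA_{1,1}$ be the class of the divisor $f(x(0))=0$. Among the jets with $t^{m-1}\mid f(x)$, consider the hypersurface on which $f(x)/t^{m-1}$ vanishes at $t=c$. For $c=0$ its Gysin map is (\ref{gysin}). For $c\neq0$ it is the exterior product with the divisor of $f$. Gysin maps commute with specialization. Restricting to the open family (\ref{twopoints}), we see that (\ref{gysin}) restricts to multiplication by $z_0$ from $M(X_{m-1})$ to $M(X_m)$.

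Let $z\in\cA_{m,\beta}$ with $\beta<\sigma m$. The cycle class $z^l$ extends to $J_{lm}$ by taking closures. So for large $l$ we have $z^l=z_0y$, with $y$ in the even part of $\cM$. This even part is a commutative ring, finite over $\cA$. By lying over, every prime ideal of $\cA$ containing $z_0$ contains $z$. Hence, for $\lambda<\sigma$, the ring $\cA(\lambda)/(z_0)$ has dimension zero. If $\lambda\neq1$, then $z_0=0$ in $\cA(\lambda)$, and $\delta(\lambda)=0$. If $\lambda=1$, then $\delta(\lambda)\leq1$. $\quad\Box$

\vspace{0.4cm}

\noindent\textsl{Remark.} (1) Let $f$ be defined over a number field, and let $b_f$ be its Bernstein--Sato polynomial. Suppose that $(s+\lambda)^{\delta(\lambda)}$ divides $b_f(s)$ for all $\lambda$. Then the theorem gives the strong monodromy conjecture for $f$, with multiplicities, at every prime and for every character. This divisibility is a statement of complex geometry, and we leave it open.

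(2) The theorem is an upper bound. We do not claim that every $\lambda$ with $\delta(\lambda)>0$ gives a pole over a given field. The relevant strata may have no rational points, and traces of Frobenius may cancel.

\end{document}
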